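\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\zA{\mathbb A}\def\zB{\mathbb B}\def\zF{\mathbb F}
\def\cA{\mathcal A}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\bs{\mathbf s}
\def\CSP{\mathrm{CSP}}\def\size{\mathsf{size}}\def\rank{\mathsf{rank}}
\def\MAX{\mathsf{MAX}}\def\ve{\varepsilon}\def\vf{\varphi}

\title{A short proof of the dichotomy theorem for nonuniform CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Bulatov and Zhuk that every nonuniform
constraint satisfaction problem over a finite set is solvable in polynomial time or
is NP-complete. An elementary recursion reduces every problem with a Taylor
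polymorphism to the few subpowers algorithm.
\end{abstract}

\tableofcontents

\section{Introduction}

An instance of the Constraint Satisfaction Problem (CSP) asks for an assignment of
values to variables under which certain tuples of variables belong to prescribed
relations. Requiring these relations to come from a fixed set $\Gamma$, a
\emph{constraint language}, gives the \emph{nonuniform} problem $\CSP(\Gamma)$.
Schaefer \cite{Sch} classified such problems over a 2-element set, and Hell and
Ne\v set\v ril \cite{HN} did so for undirected graphs. Feder and Vardi \cite{FV}
conjectured that no finite language over a finite set gives a problem of
intermediate complexity.

The algebraic approach \cite{JCG,BJK} identified the expected borderline and
established hardness on one side of it. On the other side it produced two general
algorithms, local consistency \cite{BK} and the few subpowers algorithm
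\cite{IMMVW}. The conjecture was settled in 2017 by Bulatov \cite{Bul} and,
independently, by Zhuk \cite{Zhuk}. Both proofs enforce a strong form of consistency
and then analyze in depth the instances that have it. Bulatov does this with coloured
graphs, tame congruence theory and centralizers, and Zhuk with strong subalgebras and
bridges. Later work has unified and streamlined these theories
\cite{BBBKZ,BDMPU,SMB}. The simplest complete proof known to us is Zhuk's second one
\cite{Zhuk24}, which still rests on an extensive theory of strong and linear
subalgebras.

This paper gives a proof that needs no such analysis.

\begin{theorem}\label{the:main}
If $\Gamma$ is a finite constraint language over a finite set, then $\CSP(\Gamma)$
belongs to P or is NP-complete.
\end{theorem}

We also obtain the stronger algebraic form of the result, in which one algorithm
handles all relations invariant under a given algebra, whatever their arity.

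\begin{theorem}\label{the:main2}
Let $\zA$ be a finite idempotent algebra with a Taylor term operation, for instance a
weak near-unanimity one. Then a single polynomial time algorithm solves all instances
of $\CSP(\zA)$.
\end{theorem}

The results used without proof all predate the resolution of the conjecture. They are
the hardness theorem (Theorem~\ref{the:hard}) and the tractability of algebras without
cube term blockers by the few subpowers algorithm (Theorem~\ref{the:few}). We do not
use congruences, the absorption theorem, cyclic terms or the characterization of
bounded width. The only local propagation in the algorithm is arc consistency.

The closest earlier work is Mar\'oti's reduction \cite{Mar}, see also
\cite[Section~4]{SMB}. It solves an auxiliary instance over smaller domains in order
to find a retraction of the given instance. Consistent mappings, retracts and the
basic form of the auxiliary instance are taken from there. For a suitable binary term
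$x\cdot y$, Mar\'oti's reduction eliminates a domain under two hypotheses:
\begin{itemize}
\item[(i)] none of the mappings $y\mapsto a\cdot y$ is surjective;
\item[(ii)] the elements $b$ for which $x\mapsto x\cdot b$ is surjective generate a
proper subalgebra.
\end{itemize}
For semilattices of Mal'tsev blocks, Bulatov \cite{BulSBM} used it to reduce the
problem to domains that are Mal'tsev or have a neutral element, and treated those by
block-minimality. We follow the same division into cases, and our induction parameter
is modelled on the one in \cite{Bul}.

There are two new steps. The first is the Substitution Lemma, which searches for
mappings of several variables and substitutes solutions into them one at a time. With
it, (ii) can be replaced by the existence of a single non-surjective mapping
$x\mapsto x\cdot b$. The second step handles the failure of (i). In that case the
domain has a neutral element, and the same lemma yields consistent mappings on the
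remaining elements whose composition is constant. That constant is a solution.

Part~\ref{part:outline} fixes the terminology, states the ingredients, and derives
Theorems~\ref{the:main} and~\ref{the:main2} from them. The ingredients are proved in
Part~\ref{part:tech}.

\part{Outline of the algorithm}\label{part:outline}

\section{Background on CSP}

\subsection{CSP, algebras and Taylor operations}

We write $[n]$ for $\{1,\dots,n\}$ and $\ba[i]$ for the $i$th entry of a tuple $\ba$.
Operations and families of mappings act on tuples coordinatewise. An instance $\cP$
consists of a set $V$ of variables, a domain $A_v$ for each $v\in V$, and constraints
$\langle\bs,R\rangle$, where $\bs=(v_1,\dots,v_\ell)$, $\ell\ge1$, and
$R\subseteq A_{v_1}\times\dots\times A_{v_\ell}$ is given as a list of tuples. A
\emph{solution} is an assignment $\sigma$ with $\sigma(v)\in A_v$ and
$\sigma(\bs)\in R$ for all variables and constraints. To \emph{solve} an instance
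means to find a solution or to report that there is none.

All our algebras are finite and \emph{idempotent}: $f(x,\dots,x)=x$ for every
operation $f$. Hence singletons are subuniverses, that is, sets closed under the
operations. We count the empty set as a subuniverse too. A \emph{unary polynomial} is
a mapping $x\mapsto f(x,b_1,\dots,b_m)$ with $f$ a term and the $b_i$ fixed elements.
In $\CSP(\zA)$ the constraint relations are arbitrary subuniverses of powers of $\zA$.
A \emph{polymorphism} of a language is an operation preserving all its relations. See
\cite{BKW} for more background.

An idempotent $r$-ary operation $w$ is a \emph{Taylor operation} if for every
$i\in[r]$ it satisfies an identity
\begin{equation}\label{equ:taylor}
w(z_1,\dots,z_r)=w(z'_1,\dots,z'_r),\qquad z_j,z'_j\in\{x,y\},\quad z_i=x,\ z'_i=y.
\end{equation}
Weak near-unanimity operations are examples.

\begin{theorem}[\cite{BJK,Tay}]\label{the:hard}
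Let $\Gamma$ be a finite language over a finite set, and let $\Gamma'$ be its core
expanded by all singleton unary relations. Then $\CSP(\Gamma)$ and $\CSP(\Gamma')$
are polynomial time equivalent. If $\Gamma'$ has no Taylor polymorphism, they are
NP-complete.
\end{theorem}

From now on we fix a $k$-element set $A$, a Taylor operation $w$ on $A$, and
identities (\ref{equ:taylor}) for it. Let $\cA$ be the class of all algebras whose
universe is a nonempty subset of $A$ and whose only basic operation, also denoted by
$w$, is idempotent, $r$-ary and satisfies these identities. This class is finite,
contains $(A;w)$, and is closed under subalgebras. In an instance of $\CSP(\cA)$ each
domain is an algebra $\zA_v\in\cA$, and each constraint relation is a subuniverse of
the product of the corresponding domains. All instances below are of this kind.

A mapping $p\colon B\to B$ is a \emph{retraction} if $p\circ p=p$. Put $N=k!$. If
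$B\subseteq A$ and $p\colon B\to B$ is any mapping, then $p^N$ is a retraction, and it
is the identity when $p$ is a permutation. For a retraction $p$ of $\zB\in\cA$, the
\emph{retract} $p(\zB)$ is the set $p(B)$ with the operation $p\circ w$. This
operation is idempotent and satisfies (\ref{equ:taylor}), so $p(\zB)\in\cA$.

\begin{lemma}\label{lem:retract}
Let $R$ be a subuniverse of $\zB_1\times\dots\times\zB_\ell$, and let
$p=(p_1,\dots,p_\ell)$ be retractions of the factors with $p(R)\subseteq R$. Then
$p(R)=R\cap\prod_ip_i(B_i)$, and this set is a subuniverse of $\prod_ip_i(\zB_i)$.
\end{lemma}

\begin{proof}
The equality holds because $p$ fixes every tuple of $\prod_ip_i(B_i)$. The operation
$w$ takes tuples from $p(R)\subseteq R$ into $R$, so $p\circ w$ takes them into $p(R)$.
\end{proof}

\subsection{Blockers and the few subpowers algorithm}

A \emph{(cube term) blocker} of an algebra is a pair $(C,D)$ of subuniverses with
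$\varnothing\ne C\subsetneq D$ such that every term $f$ has a position $i$ for which
\[
f(D,\dots,D,C,D,\dots,D)\subseteq C\qquad(C\text{ in position }i).
\]
We call such a position \emph{special} for $f$. Algebras without blockers are called
\emph{blocker free}. One-element algebras are blocker free, and so are subalgebras of
blocker free algebras.

\begin{theorem}[\cite{MMM,BIMMVW,IMMVW}]\label{the:few}
Let $\zF$ be a finite idempotent blocker free algebra.\\
(1) There is a term $g(x_1,\dots,x_m)$ such that, for every $i\in[m]$, the algebra
$\zF$ satisfies an identity $g(z_1,\dots,z_m)=x$ with all $z_j\in\{x,y\}$ and
$z_i=y$.\\
(2) A single polynomial time algorithm solves all instances of $\CSP(\zF)$.
\end{theorem}

Indeed, $\zF$ has a cube term by \cite{MMM}, which gives (1). It then has an edge term
by \cite[Theorem~2.12]{BIMMVW}, and the algorithm of \cite{IMMVW} gives (2). A
decision procedure suffices here, since a solution can be found by fixing the
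variables one by one. The theorem extends to several domains in a routine way.

\begin{prop}\label{pro:base}
One term $g$, with one set of identities, satisfies Theorem~\ref{the:few}(1) in all
blocker free members of $\cA$. Instances all of whose domains are blocker free can be
solved in polynomial time.
\end{prop}

\section{Solving CSPs}

\subsection{Multiplication and consistent mappings}

\paragraph{Multiplication.}
The algorithm is built around one binary term. Its role is similar to that of the
multiplication in \cite{Bul}.

\begin{lemma}\label{lem:mult}
There is a binary term $x\cdot y$ such that the following hold in every $\zB\in\cA$.
\begin{itemize}
\item[(M1)] $x\cdot(x\cdot y)=x\cdot y$.
\item[(M2)] If $\zB$ is blocker free, then $x\cdot y=x$.
\item[(M3)] If $\zB$ has a blocker, then $x\mapsto x\cdot b$ is not injective for
some $b\in B$.
\item[(M4)] If $e\cdot B=B$, then $e\cdot y=y$ for all $y$, and $a\cdot b=e$ only
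when $a=b=e$.
\end{itemize}
\end{lemma}

An element $e$ with $e\cdot B=B$ is called a \emph{unit}. We use two terms derived
from multiplication:
\[
\lambda(x,y)=x\cdot y,\qquad
\rho(x,y)=(\cdots((y\cdot x)\cdot x)\cdots)\cdot x\quad(N\text{ factors }x).
\]
For $\ve\in\{\lambda,\rho\}$ and $d\in B$, let $\ve_d$ be the mapping
$y\mapsto\ve(d,y)$. It is a retraction, by (M1) for $\lambda$ and by the choice of $N$
for $\rho$. Condition (M2) gives
\begin{equation}\label{equ:free}
\lambda_d(B)=\{d\}\quad\text{and}\quad\rho_d(\zB)=\zB
\qquad\text{if $\zB$ is blocker free.}
\end{equation}
A mapping $B\to B$ is \emph{elementary} if it has the form $x\mapsto\ve(x,\vf(x))$,
where $\ve\in\{\lambda,\rho\}$ and $\vf$ is a unary polynomial of $\zB$.

\begin{lemma}[The Contraction Lemma]\label{lem:contraction}
Let $\zB\in\cA$, and let $K\subseteq B$ be a nonempty set with $K\cdot B\subseteq K$
and $B\cdot K\subseteq K$. Then some composition of elementary mappings is constant on
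$K$.
\end{lemma}

\paragraph{Auxiliary instances.}
Let $\cP$ be an instance, and let $K=(K_v)_{v\in V}$ be a family of nonempty sets
$K_v\subseteq A_v$, not necessarily subuniverses. For a constraint
$\langle\bs,R\rangle$, let $R^K$ be the set of tuples of $R$ whose entries all lie in
the corresponding sets $K_v$. A family $p$ of mappings $p_v\colon K_v\to A_v$ is
\emph{consistent on $K$} if $p(R^K)\subseteq R$ for every constraint. If $K_v=A_v$
for all $v$, we simply call it \emph{consistent}.

For $\ve\in\{\lambda,\rho\}$ and $m\ge0$ we define an instance $\cP(\ve,K,m)$.
\begin{itemize}
\item Its variables are the tuples $(v,d,b_1,\dots,b_m)$ with $v\in V$, $d\in K_v$ and
$b_1,\dots,b_m\in A_v$. The domain of such a variable is the retract $\ve_d(\zA_v)$.
\item For every constraint $\langle(v_1,\dots,v_\ell),R\rangle$ of $\cP$, every
$\ba\in R^K$ and all $\bb_1,\dots,\bb_m\in R$, it has a constraint with scope
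$\big((v_i,\ba[i],\bb_1[i],\dots,\bb_m[i])\big)_{i\in[\ell]}$ and relation
$\{\ve(\ba,\bb)\mid\bb\in R\}$.
\end{itemize}
Apply Lemma~\ref{lem:retract} to the retractions $\ve_{\ba[i]}$. It shows that this is
an instance of $\CSP(\cA)$, and that its solutions are exactly the families $h$ of
mappings $h_v\colon K_v\times A_v^m\to A_v$ such that
\begin{itemize}
\item[(H1)] $h_v(d,b_1,\dots,b_m)\in\ve_d(A_v)$ for all $v$ and all arguments;
\item[(H2)] $h(\ba,\bb_1,\dots,\bb_m)\in R$ for every constraint
$\langle\bs,R\rangle$, every $\ba\in R^K$ and all $\bb_1,\dots,\bb_m\in R$.
\end{itemize}
An \emph{$(\ve,K)$-query} is an instance obtained from some $\cP(\ve,K,m)$ with
$m\le k$ by restricting some of its domains to singletons. Queries can be constructed
in polynomial time, since each constraint $\langle\bs,R\rangle$ gives rise to at most
$|R|^{k+1}$ constraints with at most $|R|$ tuples each.

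A \emph{bound} for a variable $v$ of $\cP$ is a proper, possibly empty, subuniverse of
$\zA_v$ that contains $\sigma(v)$ for every solution $\sigma$ of $\cP$. The next lemma
says that any elementary mapping of one domain can be extended to the whole instance,
unless we discover a bound.

\begin{lemma}[The Substitution Lemma]\label{lem:substitution}
Let $\cP,K,\ve$ be as above, let $v\in V$, and let $\vf$ be a unary polynomial of
$\zA_v$. In polynomial time, solving at most $k(k+1)$ $(\ve,K)$-queries, one can find
either\\
(a) a bound for $v$, or\\
(b) a family $p$ consistent on $K$ such that $p_u(d)\in\ve_d(A_u)$ for all $u\in V$,
$d\in K_u$, and $p_v(d)=\ve(d,\vf(d))$ for all $d\in K_v$.
\end{lemma}

\subsection{The algorithm}

Let $\size(\cP)$ be the largest cardinality of a domain of $\cP$ that has a blocker,
or $0$ if there is no such domain. Let $\MAX(\cP)$ be the set of variables whose
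domains have a blocker and have this cardinality. We call $\cP$ \emph{unital} if
$\zA_v$ has a unit for every $v\in\MAX(\cP)$. With $n=\size(\cP)$, set
\[
\rank(\cP)=\begin{cases}
0&\text{if $n=0$,}\\
2n-1&\text{if $n>0$ and $\cP$ is unital,}\\
2n&\text{otherwise.}
\end{cases}
\]
Restricting a domain to a nonempty proper subuniverse, and the constraints
accordingly, never increases the rank. Indeed, the new domain is either blocker free
or has fewer than $n$ elements, and the other domains do not change.

Instances of rank $0$ are covered by Proposition~\ref{pro:base}. The other two cases
are covered by the following theorems.

\begin{theorem}\label{the:unital}
Let $\size(\cP)>0$ and let $\cP$ be unital. In polynomial time, solving $O(|V|)$
instances of smaller rank, one can find a solution of $\cP$ or a bound for one of its
variables.
\end{theorem}

\begin{theorem}\label{the:non-unital}
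Let $\size(\cP)>0$ and let $\cP$ be not unital. In polynomial time, solving $O(1)$
instances of smaller rank, one can find either a bound for one of its variables, or a
consistent family $q$ of retractions that is the identity on every blocker free domain
but not on every domain.
\end{theorem}

For such a family $q$, let $q(\cP)$ be the instance with domains $q_v(\zA_v)$ and
constraints $\langle\bs,q(R)\rangle$. It belongs to $\CSP(\cA)$ by
Lemma~\ref{lem:retract}. Its solutions are solutions of $\cP$, and $q$ maps every
solution of $\cP$ to a solution of $q(\cP)$. No domain grows and the blocker free
domains are unchanged, so $\size(q(\cP))\le\size(\cP)$. As $\cP$ is not unital, it
follows that $\rank(q(\cP))\le\rank(\cP)$.

\begin{algorithm}[ht]
\caption{Procedure {\sf Solve}}
\begin{algorithmic}[1]
\REQUIRE An instance $\cP$ of $\CSP(\cA)$
\ENSURE A solution of $\cP$, or `NO' if there is none
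\WHILE{$\rank(\cP)>0$}
\STATE Apply Theorem~\ref{the:unital} or Theorem~\ref{the:non-unital}, calling
{\sf Solve} on the instances of smaller rank
\STATE If the outcome is a solution, return it
\STATE If the outcome is an empty bound, return `NO'
\STATE If the outcome is a nonempty bound for $v$, restrict $\zA_v$ to it
\STATE If the outcome is a family $q$ of retractions, replace $\cP$ with $q(\cP)$
\ENDWHILE
\STATE Solve $\cP$ by Proposition~\ref{pro:base} and return the result
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorems~\ref{the:main} and~\ref{the:main2}]
Lines 5 and 6 preserve solvability, create no new solutions, and do not increase the
rank. So {\sf Solve} is correct by induction on the rank. These lines also decrease
$\sum_v|A_v|$ and do not enlarge any relation, so the loop is executed at most $k|V|$
times. Each execution takes polynomial time apart from $O(|V|)$ recursive calls, which
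are made on instances of polynomial length and smaller rank. The depth of recursion is
at most the constant $2k$. Hence {\sf Solve} runs in polynomial time.

If $w$ is a Taylor term operation of $\zA$, every instance of $\CSP(\zA)$ is an
instance of $\CSP(\cA)$ with all domains equal to $(A;w)$. This proves
Theorem~\ref{the:main2}. For Theorem~\ref{the:main}, take $\Gamma'$ from
Theorem~\ref{the:hard}. If it has a Taylor polymorphism $w$, then
Theorem~\ref{the:main2} applied to $(A;w)$ puts $\CSP(\Gamma')$, and so
$\CSP(\Gamma)$, in P. Otherwise $\CSP(\Gamma)$ is NP-complete.
\end{proof}

\paragraph{Comments on the algorithm.}
The terms and polynomials it needs depend only on the finite class $\cA$ and can be
tabulated in advance. Each level of recursion may raise the length of the instance to
a power of about $k+2$. The exponent we obtain is therefore exponential in $k$, which
is worse than the bound stated in \cite{Bul}.

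\part{Technicalities}\label{part:tech}

\section{Blockers and multiplication}

\subsection{Proof of Proposition~\ref{pro:base}}

We first recall why a product of two blocker free algebras is blocker free. Suppose
that $(C,D)$ is a blocker of $\zB_1\times\zB_2$. If $C$ and $D$ have different
projections to $B_1$, these projections form a blocker of $\zB_1$. Otherwise choose
$(a,b)\in D\setminus C$. The sets $\{y\mid(a,y)\in C\}$ and $\{y\mid(a,y)\in D\}$ are
nonempty and distinct, and by idempotence they form a blocker of $\zB_2$.

Hence Theorem~\ref{the:few} applies to the product $\zF$ of all blocker free members
of $\cA$. The identities of $g$ hold in every factor. By idempotence each factor
embeds into $\zF$: fix the remaining coordinates arbitrarily. These embeddings turn an
instance with blocker free domains into an instance of $\CSP(\zF)$, in which the
domains become unary constraints. \qed

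\subsection{Proof of Lemma~\ref{lem:mult}}

Say that a binary term $t$ \emph{absorbs} a blocker $(C,D)$ if $t(C,D)\subseteq C$ and
$t(D,C)\subseteq C$. Let $T$ be the set of binary terms that absorb all blockers of
all members of $\cA$, and satisfy $t(x,y)=x$ in all blocker free members.

\medskip\noindent{\sc Step 1.} Some term $u$ absorbs all blockers.

\smallskip
That blockers in Taylor algebras give binary absorption is known, see
\cite{Zhuk21,BBBKZ}; here is a direct argument. Let $u_i(x,y)$ be the left side of the
$i$th identity (\ref{equ:taylor}). If position $i$ of $w$ is special for $(C,D)$, the
left side shows that $u_i(C,D)\subseteq C$, and the right side shows that
$u_i(D,C)\subseteq C$. So every blocker is absorbed by some $u_i$.

For binary terms $s,t$, put $(s*t)(x,y)=s(t(x,y),t(y,x))$. Let $x,y\in D$ with at
least one of them in $C$. If $t$ absorbs $(C,D)$, both arguments of $s$ lie in $C$.
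In any case at least one of them does, because $t$ has a special position. Thus $s*t$
absorbs every blocker absorbed by $s$ or by $t$, and we can take
$u=u_1*(u_2*(\cdots*u_r))$.

\medskip\noindent{\sc Step 2.} The set $T$ is nonempty.

\smallskip
Take $g(x_1,\dots,x_m)$ from Proposition~\ref{pro:base}, and let $g_i(x,y)$ be the
left side of its identity with $y$ in position $i$. Define $t_0=x$ and
$t_i=u(t_{i-1},g_i)$ for $i\in[m]$. In a blocker free algebra every $g_i$ equals $x$,
and hence so does $t_m$. Now let $(C,D)$ be a blocker and $x,y\in D$. If $x\in C$,
then all the $t_i$ take values in $C$. If $y\in C$ and position $i$ is special for
$g$, then $g_i(x,y)\in C$, so $t_j(x,y)\in C$ for all $j\ge i$. Therefore $t_m\in T$.

\medskip\noindent{\sc Step 3.} The choice of the term.

\smallskip
If $s,t\in T$, then clearly $s(x,t(x,y))$ and $s(x,t(y,x))$ belong to $T$. For
$t\in T$, let $\hat t(x,y)$ be the result of applying the mapping $t(x,\cdot)$ to $y$
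a total of $N$ times. Then $\hat t$ belongs to $T$ and satisfies (M1), and
$\hat t(a,B)\subseteq t(a,B)$ for all $\zB\in\cA$ and $a\in B$. Among the terms of $T$
satisfying (M1), choose $x\cdot y$ so that
\[
\sum_{\zB\in\cA}\ \sum_{a\in B}|a\cdot B|
\]
is as small as possible. Then (M1) and (M2) hold. If $(C,D)$ is a blocker and
$b\in C$, the mapping $x\mapsto x\cdot b$ sends $D$ into the smaller set $C$. This
gives (M3).

For (M4), put $s(x,y)=x\cdot(y\cdot x)$. We have $s\in T$ and
$\hat s(a,B)\subseteq s(a,B)\subseteq a\cdot B$ for all $\zB$ and $a$. By minimality
all these inclusions are equalities. Suppose $e\cdot B=B$. Then $\lambda_e$ is a
surjective retraction, so $e\cdot y=y$ for all $y$. Consequently
$B\cdot e=s(e,B)=B$, and $y\mapsto y\cdot e$ is a permutation. If $a\cdot b=e$, then
\[
a\cdot e=a\cdot(a\cdot b)=a\cdot b=e=e\cdot e.
\]
Hence $a=e$, and then $b=e\cdot b=e$. \qed

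\subsection{Proof of the Contraction Lemma}

Let $M$ be the set of compositions of elementary mappings. Its members are unary
polynomials of $\zB$, and they map $K$ into $K$. As is customary in tame congruence
theory \cite{HM}, we choose $\pi\in M$ for which $U=\pi(K)$ is as small as possible.
For $\psi\in M$, the set $(\pi\circ\psi)(U)=(\pi\circ\psi\circ\pi)(K)$ is contained in
$U$ and cannot be smaller than $U$. Thus
\begin{equation}\label{equ:permutes}
\pi\circ\psi\text{ permutes $U$ for every $\psi\in M$.}
\end{equation}

For $d\in U$, the mapping $\rho_d$ is the $N$th power of the elementary mapping
$x\mapsto\lambda(x,d)$, so it belongs to $M$. By (\ref{equ:permutes}),
$(\pi\circ\rho_d)^N$ is the identity on $U$. Fix $b\in U$ and define unary polynomials
\[
\vf_0(x)=b,\qquad \vf_{i+1}(x)=\pi\big(\rho(x,\vf_i(x))\big).
\]
Then $\vf_N(d)=(\pi\circ\rho_d)^N(b)=b$ for every $d\in U$. On the other hand,
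$\vf_N=\pi\circ\psi$ for the elementary mapping $\psi(x)=\rho(x,\vf_{N-1}(x))$, so
$\vf_N$ permutes $U$ by (\ref{equ:permutes}). Therefore $|U|=1$. \qed

\section{Proof of the Substitution Lemma}

We maintain a set $S\subseteq A_v$ that contains $\sigma(v)$ for every solution
$\sigma$ of $\cP$. Initially $S=A_v$. If $S$ does not generate $\zA_v$, the
subuniverse it generates is a bound and we stop.

Otherwise let $S=\{c_1,\dots,c_m\}$. Every constant occurring in $\vf$ is the value of
a term at $c_1,\dots,c_m$. So there is a term $f$ with
\[
\vf(x)=f(x,c_1,\dots,c_m)\qquad\text{for all }x\in A_v.
\]
For $j=0,\dots,m$, let $\cQ_j$ be the query obtained from $\cP(\ve,K,j)$ by requiring
\begin{equation}\label{equ:pin}
h_v(d,b_1,\dots,b_j)=\ve\big(d,f(d,b_1,\dots,b_j,c_{j+1},\dots,c_m)\big)
\end{equation}
for all $d\in K_v$ and $b_1,\dots,b_j\in A_v$. Only the mapping $h_v$ is prescribed;
the $h_u$ with $u\ne v$ are not. We solve all these queries.

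The query $\cQ_m$ has a solution, namely the term $\ve(x,f(x,y_1,\dots,y_m))$
interpreted in every domain. If $\cQ_0$ has a solution, this solution is a family as
in (b) and we stop. In the remaining case there is $j\in[m]$ such that $\cQ_j$ has a
solution $h$ while $\cQ_{j-1}$ has none.

We claim that no solution $\sigma$ of $\cP$ has $\sigma(v)=c_j$. Given such a
$\sigma$, define for all $u\in V$
\[
h'_u(d,b_1,\dots,b_{j-1})=h_u(d,b_1,\dots,b_{j-1},\sigma(u)).
\]
The family $h'$ inherits (H1) from $h$. It satisfies (H2) because $\sigma(\bs)\in R$
for every constraint $\langle\bs,R\rangle$. It satisfies (\ref{equ:pin}) for $j-1$
because $\sigma(v)=c_j$. So $h'$ solves $\cQ_{j-1}$, a contradiction.

We may therefore remove $c_j$ from $S$ and start again, with a new term $f$. There are
at most $k$ rounds, each with at most $k+1$ queries. \qed

\section{Proofs of Theorems~\ref{the:unital} and~\ref{the:non-unital}}

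Throughout this section $n=\size(\cP)>0$.

\subsection{Unital instances}

The projection of a constraint relation to one coordinate is a subuniverse. If one of
these projections is proper, it is a bound and we are done. So assume that each is the
whole domain.

For $v\in\MAX(\cP)$ choose a unit $e_v$ and put $K_v=A_v\setminus\{e_v\}$. This set is
nonempty, because an algebra with a blocker has at least two elements. For all other
$v$ put $K_v=A_v$. By (M4),
\begin{equation}\label{equ:ideal}
K_v\cdot A_v\subseteq K_v\quad\text{and}\quad A_v\cdot K_v\subseteq K_v
\qquad\text{for all }v\in V.
\end{equation}
In particular, $\ve_d(A_v)\subseteq K_v$ whenever $d\in K_v$ and
$\ve\in\{\lambda,\rho\}$.

\medskip\noindent{\sc Claim 1.} $R^K\ne\varnothing$ for every constraint
$\langle\bs,R\rangle$.

\smallskip
Multiply all the tuples of $R$ together, in any order. The product belongs to $R$. In
each coordinate some factor lies in the corresponding set $K_v$, since the projection
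is all of $A_v$. By (\ref{equ:ideal}) the product lies in $R^K$.

\medskip\noindent{\sc Claim 2.} Every $(\lambda,K)$-query and every $(\rho,K)$-query
has smaller rank than $\cP$.

\smallskip
Consider a domain $\ve_d(\zA_v)$ with $d\in K_v$. If $\zA_v$ is blocker free, so is
this domain, by (\ref{equ:free}). Otherwise it has at most $|K_v|<n$ elements. The
rank of the query is thus at most $2n-2$.

\medskip
For each $v\in V$, the Contraction Lemma and (\ref{equ:ideal}) provide a sequence of
elementary mappings of $\zA_v$ whose composition is constant on $K_v$. Its length is
bounded by a constant depending only on $\cA$. We apply the Substitution Lemma to each
mapping of each sequence. By Claim~2 this requires solving $O(|V|)$ instances of
smaller rank. If some application returns a bound, we are done.

Otherwise each application returns a family $p$ consistent on $K$ with
$p_u(d)\in\ve_d(A_u)\subseteq K_u$ for all $u\in V$ and $d\in K_u$. Such a family maps
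every $K_u$ into itself and every $R^K$ into itself, and these properties are
preserved by composition. Composing the families obtained for $v$ in the order of the
sequence, we get a family $p^v$ whose $v$-component is constant.

Let $p^*$ be the composition of all the $p^v$, $v\in V$, in any order. The
$v$-component of $p^*$ is a composition of mappings $K_v\to K_v$ one of which is
constant. So it is constant; call its value $\sigma(v)$. For any constraint
$\langle\bs,R\rangle$, Claim~1 provides $\ba\in R^K$, and
\[
\sigma(\bs)=p^*(\ba)\in R.
\]
Thus $\sigma$ is a solution of $\cP$, and Theorem~\ref{the:unital} is proved. \qed

\subsection{Instances that are not unital}

Now $\rank(\cP)=2n$. Put $K_u=A_u$ for all $u\in V$, and consider a domain
$\lambda_d(\zA_u)$ of $\cP(\lambda,K,m)$. If $\zA_u$ is blocker free, this domain is a
singleton by (\ref{equ:free}). Otherwise $|A_u|\le n$, so the domain has fewer than
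$n$ elements unless $|A_u|=n$ and $d\cdot A_u=A_u$. In that case $\lambda_d$ is the
identity, and the domain is $\zA_u$ itself, which has the unit $d$. Hence every
$(\lambda,K)$-query has rank at most $2n-1$.

Take $v\in\MAX(\cP)$. By (M3) there is $b\in A_v$ such that $x\mapsto x\cdot b$ is not
injective. Apply the Substitution Lemma with $\ve=\lambda$ and the constant polynomial
$\vf(x)=b$. If it returns a bound, we are done. Otherwise it returns a consistent
family $p$ such that $p_v(x)=x\cdot b$, and $p_u(d)\in\lambda_d(A_u)=\{d\}$ whenever
$\zA_u$ is blocker free. Then $q=p^N$ is a consistent family of retractions. It is the
identity on every blocker free domain, and $q_v$ is not injective. This proves
Theorem~\ref{the:non-unital}. \qed

\end{document}
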